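# Nonlinear stability of planar Boltzmann shocks in the whole space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak planar shock profiles of the hard-sphere Boltzmann equation are nonlinearly asymptotically stable in $\mathbb R^3$ and $\mathbb R^2$ under small $L^1\cap H^3$ perturbations. We assume no transverse periodicity, zero-mass condition or spectral condition. In $\mathbb R^3$ the perturbation decays like $t^{-(1-1/p)}$ in $L^p$, $2\le p\le\infty$. All constants are independent of the shock strength. The proof combines an energy estimate for the space-time gradient of the adjoint solution with Nguyen's method of deriving $L^1\to L^p$ bounds directly from $L^2$ estimates.

## 1. Introduction

Consider
$$\partial_tF+v\cdot\nabla F=Q(F,F),\qquad x=(x_1,y)\in\mathbb R\times\mathbb R^{d-1},\quad v\in\mathbb R^3, \tag{1.1}$$
where $d\in\{2,3\}$, $v\cdot\nabla=\sum_{j\le d}v_j\partial_j$, and $Q$ is the symmetric bilinear hard-sphere collision operator. For $U=(\rho,u,\vartheta)$ put
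$$M_U=\rho(2\pi\vartheta)^{-3/2}e^{-|v-u|^2/2\vartheta},\qquad \mu(U)=u_1-\sqrt{5\vartheta/3}.$$

Let $(U_-,U_+)$ be a Lax shock of the Euler equations, of small strength $\varepsilon=|U_+-U_-|$. By the symmetries of (1.1) we may assume that it is stationary, that $U_-=(1,(u_-,0,0),1)$, and that $\mu(U_-)>0>\mu(U_+)$. Then $U_\pm=U_0+O(\varepsilon)$, where
$$U_0=(1,(c_s,0,0),1),\qquad c_s=\sqrt{5/3}.$$
Write $M=M_{U_0}$. There is a steady solution $\bar F(x_1,v)$ of (1.1) joining $M_{U_-}$ to $M_{U_+}$, the *shock profile* [CN, MZ]. We study solutions $F=\bar F+\sqrt M f$. All Lebesgue and Sobolev spaces in $x$ consist of $L^2(\mathbb R^3_v)$-valued functions.

**Theorem 1.** *Let $d\in\{2,3\}$. There are $\varepsilon_0,\delta_0>0$ with the following property. If $0<\varepsilon\le\varepsilon_0$ and*
$$\delta:=\|f_0\|_{L^1(\mathbb R^d)}+\|f_0\|_{H^3(\mathbb R^d)}\le\delta_0,$$
*then (1.1) with data $\bar F+\sqrt Mf_0$ has a unique global solution with $f\in C([0,\infty);H^3)$ and $\langle v\rangle^{1/2}f\in L^2_{\rm loc}([0,\infty);H^3)$. It satisfies*
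$$\|f(t)\|_{L^p}\le C_p\,\delta\,(1+t)^{-\frac{d-1}2(1-\frac1p)},\qquad 2\le p\le\infty,\quad (d,p)\ne(2,2), \tag{1.2}$$
$$\|f(t)\|_{H^3}\le C\delta\begin{cases}(1+t)^{-1/2},&d=3,\\ (1+t)^{-1/4}\log^{1/2}(2+t),&d=2.\end{cases} \tag{1.3}$$
*For $d=3$ the decay rate of the three-dimensional heat kernel holds on time average:*
$$\int_t^\infty\|f(\tau)\|_{L^2}^2\,d\tau\le C\delta^2(1+t)^{-1/2}. \tag{1.4}$$
*The constants $\delta_0,C,C_p$ do not depend on $\varepsilon$.*

### Previous results

In one space dimension, stability of $\bar F$ was proved by Liu and Yu [LY] for zero-mass perturbations and by Yu [Y] without that restriction. In three dimensions, Deng and Xu [DX] proved stability of a superposition of two weak planar profiles on $\mathbb R\times\mathbb T^2$. There the Poincaré inequality controls every nonzero transverse mode. To my knowledge, Theorem 1 is the first stability result for a Boltzmann shock in $\mathbb R^d$, $d\ge2$, where transverse frequencies accumulate at zero.

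For finite systems of viscous conservation laws, whole-space stability is known under an Evans function hypothesis [Z, GMWZ, N]. The rates (1.2) are those of that conditional theory. Freistühler and Szmolyan [FS] verified the hypothesis for weak shocks with Laplacian viscosity. Recently Huang and Xu [HX] proved unconditional stability of weak Navier–Stokes–Fourier shocks in $\mathbb R^3$, with rate $t^{-1/4}$, for the larger data class $H^3\cap\dot H^{-1}$.

### Method

Nguyen [N] observed that low-frequency $L^1\to L^p$ bounds require neither a Green function nor a description of the glancing set. One takes a frequency-weighted $L^2$ estimate, keeps the data as a pairing, and bounds the $L^\infty_{x_1}$ norm by the energy through a one-dimensional inequality. The price is half a power of the frequency, that is, $t^{1/4}$ in decay. This suits the Boltzmann equation, whose spatial eigenvalue problem is infinite-dimensional and singular at $v_1=0$. Here that step is (4.3), and Lemma 6 recovers the lost $t^{1/4}$.

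The $L^2$ estimate that feeds this argument is our main new ingredient, Proposition 4. It builds on two ideas of [HX]:

- At the $\dot H^{-1}$ level, compression has a good sign in the normal direction and a bad sign in the transverse directions.
- A strong monotone weight, in the tradition of Goodman [Go], can be used to isolate the normal acoustic component.

Huang and Xu remove the bad terms with a curl multiplier adapted to the fluid equations. We instead estimate all first derivatives of the *adjoint* solution, including its time derivative. The equation then becomes an algebraic constraint, (3.11), which removes the bad terms.

A time-derivative estimate is also used for decay in [HX]. The use of a single reference Maxwellian follows [MZ], and the $L^1$-in-frequency norms of Section 5 follow [DLSS].

## 2. Preliminaries

Let $|\cdot|$ and $\langle\cdot,\cdot\rangle$ be the norm and inner product of $\mathcal H=L^2(\mathbb R_v^3)$. Let $\mathcal H_\pm$ have norms $|f|_\pm=|\langle v\rangle^{\pm1/2}f|$, so that $|v_jf|_-\le|f|_+$. Let $P$ be the orthogonal projection onto
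$$\mathcal N=\sqrt M\,\mathrm{span}\{1,v_1,v_2,v_3,|v|^2\},$$
and let $f^\perp=f-Pf$. A prime denotes $\partial_{x_1}$. Constants $c,C$ never depend on $\varepsilon$, time or frequency, and $\varepsilon$ is always small. Define
$$\Gamma(f,g)=M^{-1/2}Q(\sqrt Mf,\sqrt Mg),\qquad L=2\Gamma(\sqrt M,\cdot),\qquad \bar L=2\Gamma(\bar F/\sqrt M,\cdot).$$
The perturbation solves
$$\partial_tf+v\cdot\nabla f=\bar Lf+G \tag{2.1}$$
with $G=\Gamma(f,f)$.

### 2.1. Results used from the literature

**(A) Collision operator** ([Gl, Ch. 3], [MZ, §§2–3]). We have $P\Gamma=0$. The operator $L$ is symmetric with kernel $\mathcal N$. It equals $-\nu(v)$ plus a bounded operator on $\mathcal H$, where $\nu\simeq\langle v\rangle$. Moreover
$$-\langle Lf,f\rangle\ge c|f^\perp|_+^2,\qquad |\Gamma(f,g)|_-\le C(|f||g|_++|f|_+|g|). \tag{2.2}$$

**(B) Compensating function** ([K], [Gl, Ch. 3]). There are skew-adjoint finite-rank operators $\mathcal K_0(\sigma)$, smooth in $\sigma\in S^2$ and uniformly bounded from $\mathcal H_-$ to $\mathcal H_+$, such that
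$$\mathrm{Re}\langle\mathcal K_0(\sigma)(v\cdot\sigma)f,f\rangle\ge c|f|^2-C|f^\perp|_+^2 .$$
The bulk velocity of $M$ does not affect this inequality, by skew-adjointness.

**(C) The profile** ([MZ, §1, in particular Theorem 1.1], [Gi]). Let $U(x_1)$ be the corresponding Navier–Stokes profile, suitably centered, and write $\bar F=M_U+\sqrt M\,r$. There is $\beta>0$ such that, with
$$\omega(x_1)=\varepsilon^2e^{-\beta\varepsilon|x_1|},$$
we have, for $0\le k\le4$,
$$|U-U_0|\le C\varepsilon,\qquad |\partial_1^{k+1}U|+|\partial_1^kr|_+\le C\varepsilon^k\omega. \tag{2.3}$$
Along $U$ the velocity $u_1$ decreases and the temperature increases. Hence $\mu=\mu(U(x_1))$ satisfies
$$|\mu|\le C\varepsilon,\qquad -C\omega\le\mu'\le0,\qquad \int|\mu'|\,dx_1\ge c\varepsilon. \tag{2.4}$$

By (A) and (C), as operators from $\mathcal H_+$ to $\mathcal H_-$,
$$\bar L-L=O(\varepsilon),\qquad \partial_1^k\bar L=O(\omega)\quad(1\le k\le4),\qquad \bar L^*P=0. \tag{2.5}$$

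### 2.2. Fixed transverse frequency

Take the Fourier transform in $y$, with dual variable $\eta$. Until Section 5 we fix $\eta\neq0$. Thus functions depend on $x_1\in\mathbb R$ and $v$, and $\nabla=(\partial_1,\dots,\partial_d)$ means $(\partial_1,i\eta)$. Functions of $\xi=(\xi_1,\eta)$ act as Fourier multipliers. Let $(\cdot,\cdot)$ be the inner product of $L^2(\mathbb R;\mathcal H)$, and put
$$\|f\|_k=\|\langle\xi\rangle^kf\|_{L^2(\mathbb R;\mathcal H)},\qquad \|f\|_{k,\pm}=\|\langle v\rangle^{\pm1/2}f\|_k,\qquad \Pi=\langle\xi\rangle^{-2}P .$$
The corresponding spaces are $H^k$ and $H^k_\pm$.

We use the standard local theory. Let $0\le k\le4$. For data in $H^k$ and a source in $L^2(0,T;H^k_-)$, the linear equation (2.1) and its adjoint have unique solutions in $C([0,T];H^k)\cap L^2(0,T;H^k_+)$. This holds both at fixed $\eta$ and on $\mathbb R^d$. Indeed, $\partial_t\pm v\cdot\nabla+\nu$ is solved explicitly, and the remaining terms are bounded on $H^k$ or small from $H^k_+$ to $H^k_-$. Energy identities follow by mollification in $x$.

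On $\mathbb R^d$, (2.2) gives
$$\|\Gamma(f,g)\|_{H^3_-}\le C(\|f\|_{H^3}\|g\|_{H^3_+}+\|f\|_{H^3_+}\|g\|_{H^3}). \tag{2.6}$$
By contraction, small data in $H^3(\mathbb R^d)$ therefore give a unique solution of the nonlinear equation on $[0,2]$, of size at most $C\|f_0\|_{H^3}$.

Set $\mathcal K(\xi)=-i\kappa|\xi|\langle\xi\rangle^{-2}\mathcal K_0(\xi/|\xi|)$. For a small fixed $\kappa>0$, this operator is self-adjoint of norm at most $1/2$. By (A), (B) and Young's inequality,
$$\mathrm{Re}\langle(1\pm\mathcal K(\xi))(L\mp iv\cdot\xi)f,f\rangle\le-c\Big(|f^\perp|_+^2+\frac{|\xi|^2}{\langle\xi\rangle^2}|f|_+^2\Big). \tag{2.7}$$
Let $E_k(f)=(\langle\xi\rangle^{2k}(1+\mathcal K)f,f)\simeq\|f\|_k^2$. Multiply (2.7) by $\langle\xi\rangle^{2k}$ and integrate in $\xi_1$. The resulting dissipation, together with $\|\Pi f\|_0^2$, controls $\|f\|_{k,+}^2$. Absorbing $\bar L-L$ by (2.5), we obtain for solutions of (2.1) the *damping estimate*
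$$\frac d{dt}E_k(f)+c\|f\|_{k,+}^2\le C\|\Pi f\|_0^2+C\|G\|_{k,-}^2,\qquad k=1,3. \tag{2.8}$$
It remains to control $\Pi f$, which we do by duality.

## 3. The adjoint estimate

The adjoint of $-v\cdot\nabla+\bar L$ is
$$\mathcal A=v\cdot\nabla+\bar L^* .$$

### 3.1. The Euler matrices

Let $m(x_1,v)=M_{U(x_1)}/M$. For $e\in\mathcal N$ the function $me$ is a polynomial times a Gaussian, and for each $k$,
$$|\langle v\rangle^k(m-1)e|\le C_k\varepsilon|e|,\qquad |\langle v\rangle^km'e|\le C_k\omega|e|.$$
Thus $Pm$ and $Pmv_j$ are defined on $\mathcal H_-$ by duality. On $\mathcal N$ define the symmetric operators
$$S=PmP,\qquad B_j=Pmv_jP,\qquad B_j^0=Pv_jP.$$
Then $S=I+O(\varepsilon)$, $B_j=B_j^0+O(\varepsilon)$, and $S',B_j'=O(\omega)$.

Since $Q(M_U,M_U\varphi)=0$ for every collision invariant $\varphi$, we have
$$\bar L(me)=2\Gamma(r,me)=:Re\quad(e\in\mathcal N),\qquad PR=0,\quad R=O(\omega),\quad R'=O(\varepsilon\omega), \tag{3.1}$$
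where the bounds are for operators from $\mathcal N$ to $\mathcal H_-$.

**Lemma 2.**

*(a) $B_1^0$ has a one-dimensional kernel, spanned by a unit vector $\ell$, and $B_1^0\ge c_s$ on the orthogonal complement of $\ell$ in $\mathcal N$.*

*(b) The vectors $\ell,B_2^0\ell,B_3^0\ell$ are linearly independent.*

*(c) $\langle B_1'\ell,\ell\rangle=\mu'+O(\varepsilon\omega)$.*

*(d) For scalar $b\in H^1(\mathbb R)$,*
$$\int\omega|b|^2\le C\int|\mu'||b|^2+C\int|b'|^2 .$$

*Proof.* The operators $S$ and $B_1$ are the differentials at $e=0$ of the conserved densities and of the $x_1$-fluxes of the Maxwellian $M_U\exp(e/\sqrt M)$. So the eigenvalues of $S^{-1}B_1$ are the Euler characteristic speeds, the smallest being $\mu$. At $U_0$ they are $0,c_s,c_s,c_s,2c_s$. This proves (a).

With $\tilde v=v-(c_s,0,0)$, Gaussian integration gives
$$P(\tilde v_i\tilde v_j\sqrt M)=\tfrac13\delta_{ij}|\tilde v|^2\sqrt M,\qquad P(\tilde v_j|\tilde v|^2\sqrt M)=5\tilde v_j\sqrt M .$$
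Hence $\ell$ is a multiple of $(|\tilde v|^2-3c_s\tilde v_1)\sqrt M$, and $B_j^0\ell$ is a nonzero multiple of $v_j\sqrt M$ for $j=2,3$. This proves (b).

For (c), choose a smooth real $\tilde\ell(x_1)=\ell+O(\varepsilon)$ with $B_1\tilde\ell=\mu S\tilde\ell$ and $\langle S\tilde\ell,\tilde\ell\rangle=1$. Differentiation gives $\mu'=\langle(B_1'-\mu S')\tilde\ell,\tilde\ell\rangle$, and $\mu=O(\varepsilon)$.

For (d), multiply the inequality
$$|b(s)|^2\le2|b(\tau)|^2+2(|s|+|\tau|)\int|b'|^2$$
by $\omega(s)|\mu'(\tau)|$ and integrate in $s$ and $\tau$. Then use (2.4), $\int\omega\le C\varepsilon$ and $\int|s|\omega(s)\,ds\le C$. ∎

### 3.2. A weighted energy

Let $K\ge1$ be a large parameter, and assume that $K\varepsilon$ is small. Constants are independent of $K$ until $K$ is fixed at the end of §3.3. Put
$$a(x_1)=1+K\int_{-\infty}^{x_1}\omega=1+O(K\varepsilon).$$
To a function $q(x_1,v)$ associate
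$$z=z[q]=S^{-1}Pmq\in\mathcal N,\qquad n=q^\perp,$$
$$D(q)=\|n\|_{0,+}^2+\|\nabla q\|_{0,+}^2,\qquad W(q)=\int\omega|z|^2dx_1 .$$
The operator $\Theta=S^{-1}P(m-1)$ satisfies $\Theta=O(\varepsilon)$ and $\Theta'=O(\omega)$, and
$$z=Pq+\Theta n,\qquad q=z+n-\Theta n. \tag{3.2}$$
Since $\omega\le\varepsilon^2$, we have $\|\omega z\|_0\le\varepsilon W^{1/2}$. The product rule then gives
$$\|\nabla z\|_0\le CD^{1/2},\qquad \big\|\langle v\rangle\big(\nabla(amz)-\nabla Pq\big)\big\|_0\le CK\varepsilon(D+W)^{1/2}. \tag{3.3}$$

Define the symmetric real-bilinear forms
$$\mathcal E_0(J,q)=\mathrm{Re}\big[(\langle\xi\rangle^2(1-\mathcal K)J,q)-(PJ,Pq)\big],$$
$$\mathcal E(J,q)=\mathcal E_0(J,q)+\mathrm{Re}(aSz[J],z[q])=\mathcal E_0(J,q)+\mathrm{Re}(J,amz[q]).$$
By (3.2), $\mathcal E(q,q)\simeq\|q\|_1^2$. Also
$$\mathcal E_0(J,q)=\mathrm{Re}\big[(J,n)+(\nabla J,\nabla q)-(J,\langle\xi\rangle^2\mathcal Kq)\big].$$
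Because $\langle\xi\rangle^2\mathcal K=O(|\xi|)$, it follows that
$$|\mathcal E_0(J,q)|\le C\|J\|_{1,-}D(q)^{1/2}. \tag{3.4}$$

**Lemma 3.** *For $q\in H^2_+$,*
$$\mathcal E(\mathcal Aq,q)\le-cD-\frac12\int\langle(aB_1)'z,z\rangle\,dx_1+CK\varepsilon(D+W).$$

*Proof.* Write $\mathcal Aq=(v\cdot\nabla+L)q+(\bar L-L)^*n$. Apply (2.7), with the lower signs, to the first term, and apply (2.5) and (3.4) to the second. Since $\mathrm{Re}(v\cdot\nabla q,Pq)=-\mathrm{Re}(n,v\cdot\nabla Pq)$, we get
$$\mathcal E_0(\mathcal Aq,q)\le-cD+C\varepsilon D+\mathrm{Re}(n,v\cdot\nabla Pq). \tag{3.5}$$
By (3.1), (3.2) and integration by parts,
$$(\mathcal Aq,amz)=\sum_j(aB_j\partial_jz,z)-(n-\Theta n,v\cdot\nabla(amz))+(n,aRz).$$
The $B_j$ are symmetric, so the real part of the first term is $-\frac12\int\langle(aB_1)'z,z\rangle$. By (3.3), the second term is $-(n,v\cdot\nabla Pq)+O(K\varepsilon)(D+W)$. The third is $O(\varepsilon)(D+W)$. When we add (3.5), the two terms $\mathrm{Re}(n,v\cdot\nabla Pq)$ cancel. ∎

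### 3.3. The space-time gradient

**Proposition 4.** *There are $K$ and $\varepsilon_0$ such that the following holds for $\varepsilon\le\varepsilon_0$. Let $h$ and $g$ be smooth functions of $t$ with values in $H^4_+$, with $g=Pg$ and*
$$\partial_th=\mathcal Ah+g.$$
*Set $q_0=\mathcal Ah$, $q_j=\partial_jh$ for $1\le j\le d$, and*
$$\mathsf E=\sum_{\alpha=0}^d\mathcal E(q_\alpha,q_\alpha)\simeq\|\mathcal Ah\|_1^2+\|\nabla h\|_1^2,\qquad \mathsf D=\sum_{\alpha=0}^dD(q_\alpha).$$
*Then*
$$\frac{d\mathsf E}{dt}+c\,\mathsf D\le C\|g\|_2^2,\qquad \|h^\perp\|_{0,+}^2\le C(\mathsf E+\mathsf D). \tag{3.6}$$

*Proof.* Since $q_0=\partial_th-g$, every $q_\alpha$ is smooth in $t$ with values in $H^3_+$. Put $z_\alpha=z[q_\alpha]$ and $n_\alpha=q_\alpha^\perp$. Write $\mathbf z=(z_\alpha)_\alpha$, $\mathbf n=(n_\alpha)_\alpha$, and
$$\mathsf X=\mathsf D+\int\omega|\mathbf z|^2dx_1 .$$
As $\bar L^*g=0$, differentiating the equation gives
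$$\partial_tq_0=\mathcal Aq_0+v\cdot\nabla g,\qquad \partial_tq_j=\mathcal Aq_j+\partial_jg+\delta_{j1}J,\qquad J=(\bar L')^*h^\perp. \tag{3.7}$$
The definition of $q_0$ is the constraint
$$\bar L^*h^\perp=q_0-\sum_jv_jq_j. \tag{3.8}$$
Pair (3.8) with $h^\perp$ and use (2.2) and (2.5). This gives, pointwise in $x_1$,
$$|h^\perp|_+\le C(|\mathbf z|+|\mathbf n|_+), \tag{3.9}$$
which proves the second inequality in (3.6).

*Step 1: the source terms.* By (3.4), integration by parts and (3.3), the terms containing $g$ in (3.7) contribute at most $C\|g\|_2\mathsf X^{1/2}$ to $d\mathsf E/dt$.

By (2.5), (3.9) and the identity $\partial_jh^\perp=n_j$, we have $\|J\|_{1,-}\le C\varepsilon\mathsf X^{1/2}$. Hence $\mathcal E_0(J,q_1)=O(\varepsilon)\mathsf X$.

Differentiating (3.1) gives $\bar L'm=R'-\bar Lm'$ on $\mathcal N$. Therefore, by (3.8),
$$(J,amz_1)=(h^\perp,aR'z_1)-\Big(q_0-\sum_jv_jq_j,\ am'z_1\Big).$$
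The first term is $O(\varepsilon)\mathsf X$ by (3.1) and (3.9). In the second, replacing each $q_\alpha$ by $z_\alpha$ costs $C\int\omega|\mathbf n||\mathbf z|\le C\varepsilon\mathsf X$. Replacing $a$ by $1$ costs $CK\varepsilon\mathsf X$. Thus
$$\mathcal E(J,q_1)=\mathrm{Re}\int\Big\langle\sum_jB_j'z_j-S'z_0,\,z_1\Big\rangle dx_1+O(K\varepsilon)\mathsf X .$$

Now apply Lemma 3 to each $q_\alpha$, and use $(aB_1)'=K\omega B_1^0+B_1'+O(K\varepsilon\omega)$. We obtain
$$\frac12\frac{d\mathsf E}{dt}+c\,\mathsf D\le\int(\mathcal Q_1+\mathcal Q_2)\,dx_1+CK\varepsilon\mathsf X+C\|g\|_2\mathsf X^{1/2}, \tag{3.10}$$
where
$$\mathcal Q_1=-\frac K2\omega\sum_\alpha\langle B_1^0z_\alpha,z_\alpha\rangle,\qquad \mathcal Q_2=-\frac12\sum_\alpha\langle B_1'z_\alpha,z_\alpha\rangle+\mathrm{Re}\Big\langle\sum_jB_j'z_j-S'z_0,z_1\Big\rangle .$$

*Step 2: the weight controls all components but one.* Decompose $z_\alpha=b_\alpha\ell+z_\alpha^\sharp$ with $z_\alpha^\sharp\perp\ell$, and put
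$$Y^2=|\mathbf z|^2-|b_1|^2=|\mathbf z^\sharp|^2+\sum_{\alpha\ne1}|b_\alpha|^2 .$$
Apply $P$ to (3.8). Since $P\bar L^*=P(\bar L-L)^*=O(\varepsilon)$, (3.2) and (3.9) give
$$z_0-\sum_jB_j^0z_j=O(|\mathbf n|_++\varepsilon|\mathbf z|).$$
As $B_1^0\ell=0$, this implies
$$\Big|b_0\ell-\sum_{j=2}^db_jB_j^0\ell\Big|\le C(|\mathbf z^\sharp|+|\mathbf n|_++\varepsilon|\mathbf z|). \tag{3.11}$$
By Lemma 2(b), $Y\le C(|\mathbf z^\sharp|+|\mathbf n|_++\varepsilon|\mathbf z|)$. Lemma 2(a) therefore gives
$$\int\mathcal Q_1\le-\frac{c_sK}2\int\omega|\mathbf z^\sharp|^2\le-cK\int\omega Y^2+CK\varepsilon^2\mathsf X. \tag{3.12}$$

*Step 3: compression controls the last component.* $\mathcal Q_2$ is a quadratic form in $\mathbf z$ with coefficients $O(\omega)$. When $Y=0$ it equals $\frac12\langle B_1'\ell,\ell\rangle|b_1|^2$. By Lemma 2(c) and $\mu'\le0$,
$$\mathcal Q_2\le-\tfrac12|\mu'||b_1|^2+C\omega Y|\mathbf z|+C\varepsilon\omega|\mathbf z|^2 .$$
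By Young's inequality, $C\int\omega Y|\mathbf z|$ is bounded by half of the term $cK\int\omega Y^2$ in (3.12), plus $CK^{-1}\mathsf X$. So (3.10) becomes
$$\frac12\frac{d\mathsf E}{dt}+c\Big(\mathsf D+\int\omega Y^2+\int|\mu'||b_1|^2\Big)\le C(K^{-1}+K\varepsilon)\mathsf X+C\|g\|_2\mathsf X^{1/2}.$$
By (3.3), $\int|b_1'|^2\le C\mathsf D$. Lemma 2(d) then shows that the bracket on the left is at least $c\mathsf X$. Fix $K$ large and then $\varepsilon_0$ small. A last application of Young's inequality gives (3.6). ∎

## 4. Linear estimates

Let $\Lambda=\min(|\eta|^2,1)$ and
$$w(t)=w(t,\eta)=1+\theta\Lambda t,$$
where $\theta>0$ is a small constant fixed in the next proof. Define
$$[f]_T=\sup_{0\le t\le T}w\|f\|_1+\|wf\|_{L^2(0,T;H^1_+)},$$
$$\{G\}_T=\|wG\|_{L^1(0,T;H^1_-)}+\|wG\|_{L^2(0,T;H^1_-)} .$$

**Proposition 5.** *Let $f$ solve (2.1) on $[0,T]$, with $f(0)=f_0$ and $PG=0$. Then*
$$[f]_T\le C\Big(\mathbf 1_{|\eta|\le1}|\eta|^{-1/2}\|f_0\|_{L^1(\mathbb R)}+\|f_0\|_1+\{G\}_T\Big).$$

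*Proof.* Let $\phi\in C_c^\infty((0,T)\times\mathbb R;\mathcal N)$, and solve
$$-\partial_th=\mathcal Ah+\Pi\phi,\qquad h(T)=0 .$$
The time derivatives of $h$ solve the same problem with $\phi$ replaced by its time derivatives. So $h$ is smooth in $t$ with values in $H^4_+$. Since $\|\Pi\phi\|_2=\|\phi\|_0$, Proposition 4 with time reversed gives
$$-\frac{d\mathsf E}{dt}+c\mathsf D\le C\|\phi\|_0^2 .$$
We have $\mathsf D\ge c\Lambda\mathsf E$ and $\partial_tw\le\theta\Lambda w$. Hence, for small $\theta$,
$$\sup_{[0,T]}w^{-2}\mathsf E+\int_0^Tw^{-2}\mathsf D\,dt\le C\int_0^Tw^{-2}\|\phi\|_0^2\,dt. \tag{4.1}$$
Integrating $\frac d{dt}(f,h)$ and using $PG=0$, we find
$$\int_0^T(\Pi f,\phi)\,dt=(f_0,h(0))+\int_0^T(G,h^\perp)\,dt. \tag{4.2}$$

As in [N], we bound the supremum in $x_1$ by the energy:
$$|\eta|\,\|h\|_{L^\infty(\mathbb R)}^2\le\|\partial_1h\|_0^2+|\eta|^2\|h\|_0^2\le C\mathsf E. \tag{4.3}$$
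Thus $|(f_0,h(0))|\le C|\eta|^{-1/2}\|f_0\|_{L^1}\mathsf E(0)^{1/2}$. For $|\eta|>1$ we use $\|h\|_0^2\le C\mathsf E$ instead. By (3.6),
$$|(G,h^\perp)|\le C\|G\|_{0,-}(\mathsf E^{1/2}+\mathsf D^{1/2}).$$

Insert these bounds and (4.1) into (4.2), and take the supremum over $\phi$. This bounds $\|w\Pi f\|_{L^2(0,T;L^2)}$ by the right side of the proposition. Finally, multiply (2.8) with $k=1$ by $w^2$ and integrate. The term containing $\partial_tw$ is absorbed for small $\theta$. ∎

The next lemma gains $t^{-1/4}$ in passing from a time integral to a pointwise bound. On the parabolic scale $|\eta|\sim t^{-1/2}$, this cancels the loss $|\eta|^{-1/2}$.

**Lemma 6.** *Let $f$ solve (2.1), and let $t\ge2$.*

*(a) If $G=0$ on $(t/2,t)$, then $\|f(t)\|_1\le Ct^{-1/4}\|f\|_{L^2(t/2,t;H^1)}$.*

*(b) If $G=0$ on $(0,t)$, then $\|f(t)\|_1\le Ct^{1/2}\|f_0\|_{L^1(\mathbb R)}+C\|f_0\|_1$.*

*Proof.* We first show that if $G=0$ on $(t_1,t)$, then
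$$\|\partial_t\Pi f\|_{L^2(t_1,t;L^2)}\le C\|f(t_1)\|_{-1}. \tag{4.4}$$
Take $\phi$ and $h$ as in the previous proof, on the interval $(t_1,t)$. Apply (4.2) to the pair $\partial_t\phi,\partial_th$. Since $\phi$ vanishes near $t_1$, we have $\partial_th(t_1)=-\mathcal Ah(t_1)$. By Proposition 4,
$$\Big|\int_{t_1}^t(\Pi f,\partial_t\phi)\Big|\le\|f(t_1)\|_{-1}\|\mathcal Ah(t_1)\|_1\le C\|f(t_1)\|_{-1}\|\phi\|_{L^2(t_1,t;L^2)} .$$
This proves (4.4). Also, (2.8) and Gronwall's inequality give
$$\|f(t)\|_1\le C\|f(t_1)\|_1+C\sup_{[t_1,t]}\|\Pi f\|_0. \tag{4.5}$$

For (a), let $A=\|f\|_{L^2(t/2,t;H^1)}$ and choose $t_1\in[t/2,t)$ with $\|f(t_1)\|_1^2\le2A^2/t$. By (4.4),
$$\sup_{[t_1,t]}\|\Pi f\|_0^2\le\|f(t_1)\|_0^2+2A\|\partial_t\Pi f\|_{L^2(t_1,t;L^2)}\le CA^2t^{-1/2}.$$
Now use (4.5).

For (b), take $t_1=0$. By (4.4),
$$\sup_{[0,t]}\|\Pi f\|_0\le Ct^{1/2}\|f_0\|_{-1}\le Ct^{1/2}\|f_0\|_{L^1},$$
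and (4.5) applies again. ∎

## 5. Proof of Theorem 1

Let $f\in C([0,T];H^3(\mathbb R^d))\cap L^2(0,T;H^3_+(\mathbb R^d))$ solve (2.1) with $G=\Gamma(f,f)$. A hat denotes the Fourier transform in $y$. Each fixed-frequency norm is taken at the frequency of its argument. For $0\le\tau\le T$ put
$$\Phi_\tau(\eta)=[\hat f(\cdot,\eta)]_\tau .$$
We prove bounds that do not depend on $T$.

**Step 1: a convolution inequality.** We use (2.2), the embedding $H^1(\mathbb R)\subset L^\infty(\mathbb R)$, and $\langle\eta\rangle\le\langle\eta-\zeta\rangle+\langle\zeta\rangle$. They give
$$\|\hat G(t,\eta)\|_{1,-}\le C\int\|\hat f(t,\eta-\zeta)\|_1\|\hat f(t,\zeta)\|_{1,+}\,d\zeta. \tag{5.1}$$
Also $w(t,\eta)\le2w(t,\eta-\zeta)w(t,\zeta)$. Apply Hölder's inequality in time, in the forms $L^2\cdot L^2\subset L^1$ and $L^\infty\cdot L^2\subset L^2$. This yields $\{\hat G\}_\tau\le C\,\Phi_\tau*\Phi_\tau$. By Proposition 5,
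$$\Phi_\tau\le C\big(\delta\mathbf 1_{|\eta|\le1}|\eta|^{-1/2}+\Phi_0+\Phi_\tau*\Phi_\tau\big), \tag{5.2}$$
where $\Phi_0(\eta)=\|\hat f_0(\eta)\|_1$.

The data term satisfies
$$\Phi_0\le\langle\eta\rangle^{-2}\|\hat f_0\|_3,\qquad \Phi_0^2\le\|\hat f_0\|_{-1}\|\hat f_0\|_3\le C\delta\|\hat f_0\|_3 .$$
Since $d-1\le2$, it follows that $\|\Phi_0\|_{L^1\cap L^4}\le C\delta$.

Integrate (2.8) with $k=3$ in time and use (2.6). This shows that $\langle\eta\rangle^2\Phi_T\in L^2_\eta$, so $\Phi_T\in L^1\cap L^2$. By dominated convergence, $\tau\mapsto\|\Phi_\tau\|_{L^1}$ is continuous. By (5.2),
$$\|\Phi_\tau\|_{L^1}\le C\delta+C\|\Phi_\tau\|_{L^1}^2 .$$
For small $\delta$, continuity gives $\|\Phi_T\|_{L^1}\le C\delta$.

Next, $|\eta|^{-1/2}\in L^{8/5}_{\rm loc}(\mathbb R^{d-1})$, so (5.2) gives $\|\Phi_T\|_{L^{8/5}}\le C\delta+C\delta\|\Phi_T\|_{L^{8/5}}$. Thus $\|\Phi_T\|_{L^{8/5}}\le C\delta$, and Young's inequality gives $\|\Phi_T*\Phi_T\|_{L^1\cap L^4}\le C\delta^2$. Setting $\psi=\Phi_0+\Phi_T*\Phi_T$, we have shown
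$$\Phi_T\le C\Psi,\qquad \Psi:=\delta\mathbf 1_{|\eta|\le1}|\eta|^{-1/2}+\psi,\qquad \|\psi\|_{L^1\cap L^4}\le C\delta. \tag{5.3}$$

**Step 2: frequency integrals.** Put $\Psi_t=\Psi/w(t,\cdot)$. We claim that for $t\ge2$,
$$\|\Psi_t\|_{L^s}\le C_s\delta\,t^{\frac14-\frac{d-1}{2s}},\qquad 1\le s\le2,\quad (d,s)\ne(2,2). \tag{5.4}$$
There are three contributions.

- For the term $|\eta|^{-1/2}$, rescale $\eta$ by $\sqrt t$. The resulting integral converges because $s/2<d-1<5s/2$.
- For $\psi$ on $|\eta|\le1$, Hölder's inequality with $\psi\in L^4$ gives $C\delta\,t^{-\frac{d-1}2(\frac1s-\frac14)}$. This suffices because $d\le3$.
- For $\psi$ on $|\eta|>1$, the weight gives $C\delta/t$.

**Step 3: decay in $L^p$.** Fix $t\in[2,T]$ and split $\hat f=f^{(1)}+f^{(2)}$ on $[0,t]$. Here $f^{(1)}$ solves (2.1) with data $\hat f_0$ and source $\mathbf 1_{(0,t/2)}\hat G$. The function $f^{(2)}$ has zero data and source $\mathbf 1_{(t/2,t)}\hat G$. On $[t/2,t]$ the weight $w$ is comparable to $w(t)$.

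Proposition 5 gives $[f^{(1)}]_t\le C\Psi$, so Lemma 6(a) yields
$$\|f^{(1)}(t)\|_1\le Ct^{-1/4}\Psi_t. \tag{5.5}$$
Proposition 5, (5.1) and (5.3) yield
$$\|f^{(2)}(t)\|_1\le C\|\hat G\|_{(L^1\cap L^2)(t/2,t;H^1_-)}\le C\,\Psi_t*\Psi_t .$$

Let $s=p/(p-1)\in[1,2]$, and define $\sigma\in[1,4/3]$ by $2/\sigma=1+1/s$. By Young's inequality, (5.4) and $d\ge2$,
$$\|\Psi_t*\Psi_t\|_{L^s}\le\|\Psi_t\|_{L^\sigma}^2\le C\delta^2t^{\frac12-\frac{d-1}2(1+\frac1s)}\le C\delta^2t^{-\frac{d-1}{2s}}. \tag{5.6}$$
Now apply the Hausdorff–Young inequality in $y$, Minkowski's inequality, and the embedding $H^1(\mathbb R)\subset L^p(\mathbb R)$. For $(d,p)\ne(2,2)$, (5.4)–(5.6) give
$$\|f(t)\|_{L^p(\mathbb R^d)}\le C\big\|\,\|\hat f(t,\eta)\|_1\big\|_{L^s_\eta}\le C_p\delta\,t^{-\frac{d-1}2(1-\frac1p)}. \tag{5.7}$$

Suppose $d=p=2$. The bound (5.6) still holds, so only $f^{(1)}$ needs attention. On $|\eta|\ge t^{-2}$, (5.3) and (5.5) bound its $L^2_\eta$ norm by $C\delta t^{-1/4}\log^{1/2}t$. On $|\eta|<t^{-2}$, apply Lemma 6(b) to the part of $f^{(1)}$ generated by the data, and Proposition 5 to the part generated by the source. This gives
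$$\|f^{(1)}(t)\|_1\le C(\delta t^{1/2}+\psi).$$
The $L^2$ norm of the right side over $|\eta|<t^{-2}$ is at most $C\delta t^{-1/2}$. Hence
$$\|f(t)\|_{L^2(\mathbb R^2)}\le C\delta\,t^{-1/4}\log^{1/2}t. \tag{5.8}$$

For $t\le2$, the local theory and Sobolev embedding give $\|f(t)\|_{L^p}\le C\delta$ for all $2\le p\le\infty$.

**Step 4: global existence.** Integrate (2.8) with $k=3$ over $\eta$. The energy $\mathbb E=\int E_3(\hat f)\,d\eta\simeq\|f\|_{H^3(\mathbb R^d)}^2$ satisfies, by (2.6),
$$\frac{d\mathbb E}{dt}+c\|f\|_{H^3_+}^2\le C\|f\|_{L^2}^2+C\|f\|_{H^3}^2\|f\|_{H^3_+}^2 .$$
The last term is absorbed as long as $\|f\|_{H^3}\le\delta_1$, where $\delta_1$ is a small constant below the threshold of the local theory. On any such time interval,
$$\|f(t)\|_{H^3}^2\le Ce^{-ct}\delta^2+C\int_0^te^{-c(t-\tau)}\|f(\tau)\|_{L^2}^2\,d\tau .$$
Together with (5.7) and (5.8), this gives (1.3) on that interval. In particular $\|f\|_{H^3}\le C\delta\le\delta_1/2$ if $\delta_0$ is small. By continuity and the local theory the solution is global, and (1.2) and (1.3) hold for all $t$.

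Finally, let $d=3$ and $2\le t\le T$. By (5.3) and (5.4),
$$\int_t^T\|f(\tau)\|_{L^2}^2\,d\tau\le C\|\Psi_t\|_{L^2}^2\le C\delta^2t^{-1/2}.$$
Letting $T\to\infty$, and using (1.3) on $[0,2]$, proves (1.4). No constant in the proof depends on $\varepsilon\in(0,\varepsilon_0]$. ∎
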